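# Holonomic D-modules on abelian varieties are hyperkähler perverse sheaves

Claude

*Autonomous unpublished manuscript*

**Abstract.** Schnell asked which complexes on the moduli space $A^\natural$ of flat line bundles on an abelian variety are Fourier–Mukai transforms of holonomic complexes. He conjectured that the answer is "hyperkähler constructible complexes". We define these and prove the conjecture in this form, in every dimension and for arbitrary irregular singularities. Simple holonomic modules of positive Euler characteristic correspond bijectively to stable reflexive sheaves on $A^\natural$ with vanishing Chern classes. These sheaves carry hyperholomorphic metrics of moderate growth. Conversely, every reflexive sheaf with such a metric comes from a holonomic module.

## 1. Introduction

Let $A$ be a complex abelian variety of dimension $g$, and let $X=A^\natural$. Laumon [La] and Rothstein [Ro] constructed an equivalence
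$$\mathrm{FM}:D^b_{coh}(\mathcal D_A)\to D^b_{coh}(\mathcal O_X).$$
The manifold $X$ is hyperkähler. Schnell [Sc, §6] asked for the image of the holonomic subcategory $D^b_h(\mathcal D_A)$. He conjectured that it consists of "hyperkähler constructible complexes", with holonomic modules corresponding to "hyperkähler perverse sheaves". Finding the definitions is part of the problem.

**Previous results.** A *linear subvariety* of $X$ is a translate of $B^\natural$, where $A\to B$ is a quotient with connected fibres. Schnell proved that transforms of holonomic modules are perverse coherent sheaves whose jump loci are finite unions of linear subvarieties. For mixed Hodge modules, Yun [Y], extending Popa–Schnell [PS], proved that the jump loci in the de Rham and Dolbeault complex structures agree. These are necessary conditions only.

The expected metrics were known in special cases. For $g=1$, Mochizuki [M2], extending work of Jardim and Biquard–Jardim, identified wild harmonic bundles with doubly periodic instantons of finite energy. Bonsdorff and Frejlich–Jardim [FJ] treated nonsingular Higgs bundles on a curve. To my knowledge, for $g\ge2$ neither a general construction of the metrics nor a description of the image was known.

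**Results.** All coherent sheaves on $X$ are algebraic. The projection $\pi:X\to\hat A$ is an affine bundle, so $H^*(X,\mathbb Q)=H^*(\hat A,\mathbb Q)$. Fix an ample class $H$ on $\hat A$ and put $\deg\mathcal F=c_1(\mathcal F)H^{g-1}$. This defines slope stability and semistability on $X$.

**Theorem A.** *For a reflexive sheaf $\mathcal F$ on $X$, the following are equivalent.*

1. *$\mathcal F\cong\mathcal H^0\mathrm{FM}(M)$ for a holonomic module $M$.*
2. *$\mathcal F$ is the transform of a holonomic complex.*
3. *$\mathcal F$ is semistable, $\deg\mathcal F=0$, and (if $g\geq 2$) $\mathrm{ch}_2(\mathcal F)H^{g-2}=0$.*

*All Chern classes of $\mathcal F$ then vanish. Moreover, $M\mapsto\mathcal H^0\mathrm{FM}(M)$ is a bijection from simple holonomic modules with $\chi(M)>0$ to stable reflexive sheaves with $c_1=c_2=0$.*

A hermitian metric $h$ on $\mathcal F$ is *moderate* if, in an algebraic frame over some dense affine open set, the entries of $h$ and $h^{-1}$ have polynomial growth in affine coordinates.

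A *moderate hyperholomorphic sheaf* is a reflexive sheaf that is locally free outside a Zariski closed set $\Sigma$ of codimension at least $3$, together with a smooth moderate metric on $X\setminus\Sigma$ whose Chern curvature $F_h$ is $SU(2)$-invariant. The last condition means that $F_h$ has type $(1,1)$ for every complex structure in the hyperkähler family.

**Theorem B.** *If $M$ is semisimple and holonomic, then $\mathcal H^0\mathrm{FM}(M)$ is a moderate hyperholomorphic sheaf. One can take for $\Sigma$ a finite union of linear subvarieties of codimension at least $4$.*

In particular, every stable reflexive sheaf on $X$ with $c_1=c_2=0$ has a moderate hyperholomorphic metric. This is a noncompact analogue of Verbitsky's theorem [V].

Write $X=\hat A\times\mathbb C^g$ as a real manifold, with Higgs field $\theta\in\mathbb C^g$. Put $B_R=\{|\theta|\le R\}$. Its volume is proportional to $R^{2g}$.

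**Theorem C.** *Every moderate hyperholomorphic sheaf satisfies the conditions of Theorem A. Its curvature is locally square-integrable on all of $X$, and*
$$\int_{B_R}|F_h|^2=O(R^{2g-2}\log R).$$

Call $K\in D^b_{coh}(\mathcal O_X)$ *hyperkähler constructible* if the following holds for every linear subvariety $i:Z\hookrightarrow X$, including $Z=X$. Outside finitely many proper linear subvarieties of $Z$, each sheaf $\mathcal H^j(Li^*K)$ is a successive extension of restrictions of moderate hyperholomorphic sheaves on $Z$.

Call $K$ a *hyperkähler perverse sheaf* if, in addition, each locus $\{x:H^j(K\otimes^L\mathbb C_x)\ne0\}$ has quaternionic codimension at least $|j|$.

**Theorem D.** *The functor $\mathrm{FM}$ identifies $D^b_h(\mathcal D_A)$ with the hyperkähler constructible complexes, and holonomic modules with the hyperkähler perverse sheaves.*

**The condition at infinity.** Schnell's concrete proposal for reflexive sheaves asks for pointwise decay of the curvature. We use moderate growth instead, for two reasons.

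First, no condition on the curvature alone can suffice. If $g=1$ and $\deg L>0$, the bundle $\pi^*(L\oplus L^{-1})$ is unstable. Yet it is topologically trivial on the Stein manifold $(\mathbb C^*)^2$. By Grauert's theorem it is analytically trivial, so it has a flat metric.

Second, suppose $A=E\times B$ with $E$ an elliptic curve and $B\neq0$. The pullback of a nonflat example on $E^\natural$ has curvature that is constant along $B^\natural$, so it does not decay pointwise. This example also shows that the exponent $2g-2$ in Theorem C is optimal.

We do not address how regularity of $M$ is reflected in the metric.

## 2. Preliminaries

Let $V=H^0(A,\Omega^1_A)$, with basis $dz_j$. On the universal cover of $X$ we use coordinates $(\alpha,\theta)\in\mathbb C^{2g}$, representing the Higgs line bundle $(\bar\partial+\sum\alpha_jd\bar z_j,\ \sum\theta_jdz_j)$ with its constant metric. The associated $\lambda$-connection is $(\bar\partial+\sum\xi_jd\bar z_j,\ \lambda\partial+\sum\eta_jdz_j)$, where
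$$\xi=\alpha+\lambda\bar\theta,\qquad\eta=\theta-\lambda\bar\alpha.\tag{1}$$
These are holomorphic coordinates for the complex structure $I_\lambda$. We have $A^\natural=(X,I_1)$, and $\pi$ is given by $\xi$. We write $L_x$ for the harmonic line bundle given by $x\in X$.

Let $\mathbb E\to\hat A$ be the vector bundle of all $\lambda$-connections, with fibre coordinates $(\eta,\lambda)$. Then $\bar X=\mathbb P(\mathbb E)$ compactifies $X$, with boundary $D=\hat A\times\mathbb P(V)$. Put $\hat A_y=\hat A\times\{y\}\subset D$.

The normal bundle of $D$ is the pullback of $\mathcal O_{\mathbb P(V)}(1)$. Hence $D$ is nef, $D^g=[\hat A_y]$, and $D^{g+1}=0$. For any coherent extension $\bar{\mathcal F}$ of $\mathcal F$,
$$\mathrm{ch}(\mathcal F)=\mathrm{ch}(\bar{\mathcal F})|_{\hat A_y},\qquad\deg\mathcal F=c_1(\bar{\mathcal F})H^{g-1}D^g.\tag{2}$$
We also recall that $H^0(X,\mathcal O_X)=\mathbb C$ [La].

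Put $\mathsf H(X)=\mathrm{FM}(D^b_h(\mathcal D_A))$, and define $\mathsf H(Z)$ likewise for a linear subvariety $Z$. We use the following results from [Sc].

* **(S1)** These categories are thick triangulated subcategories containing $\mathcal O$. They are stable under translation, $\otimes^L$, duality and truncation, and under $Li^*$ and $i_*$ for inclusions of linear subvarieties (§10, Theorem 20.1).
* **(S2)** Let $M$ be a holonomic module. The set $\Sigma(M)$ of points $x$ with $H^j(A,\mathrm{DR}(M\otimes L_x))\neq0$ for some $j\ne0$ is a finite union of proper linear subvarieties. Outside it, $\mathrm{FM}(M)$ is a vector bundle of rank $\chi(M)$. Moreover, $\mathrm{FM}(M)\in D^{\ge0}$, and its $\mathcal H^0$ is torsion-free. A holonomic complex whose transform lies in $D^{\le0}$ itself lies in $D^{\le0}$ (§§2, 4, 19).
* **(S3)** If $M$ is simple and $\chi(M)>0$, then $\operatorname{codim}\Sigma(M)\ge4$. The sheaf $\mathcal H^0\mathrm{FM}(M)$ is reflexive and determines $M$ (§22).
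* **(S4)** A good filtration on a coherent module $N$ gives an extension of $\mathrm{FM}(N)$ to $\bar X$. Its derived restriction to $\hat A_{[v]}$ is the Mukai transform of the derived restriction of $\operatorname{gr}N$ to $A\times\{-v\}\subset T^*A=A\times V$ (Proposition 13.1).
* **(S5)** For holonomic $M$, the analytification of $\mathrm{FM}(M)$ is canonically determined by $\mathrm{DR}(M)$ (Theorem 15.2).

A vector bundle on $\hat A$ is *homogeneous* if it is a successive extension of line bundles in $\operatorname{Pic}^0$. The Mukai transform exchanges homogeneous bundles and sheaves of finite length, up to shift [Mu].

## 3. Proof of Theorem A

We add a fourth condition.

4. *$\mathcal F$ has a torsion-free extension $\bar{\mathcal F}$ that, for general $y$, is locally free along $\hat A_y$ with homogeneous restriction.*

**(1)⇒(4).** Since $\dim\operatorname{Ch}(M)\le g$, the sheaf $\operatorname{gr}M$ is finite and flat over a dense open subset of $V$. Apply (S4), take $\mathcal H^0$, and divide by torsion.

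**(4)⇒(3).** All Chern classes vanish by formula (2). A saturated subsheaf of $\mathcal F$ extends to a saturated subsheaf of $\bar{\mathcal F}$. For general $y$ this restricts to a subsheaf of the semistable bundle $\bar{\mathcal F}|_{\hat A_y}$. Its degree is therefore at most $0$.

**(3)⇒(4).** We use Langton's elementary modifications and Bogomolov's inequality in the following form [L, Theorem 3.2]. Let $D_1,\dots,D_{n-1}$ be nef divisors on a complex projective $n$-fold, with numerically nonzero product. If a torsion-free sheaf of rank $r$ is semistable for this product, then
$$\Delta\cdot D_2\cdots D_{n-1}\ge0,\qquad\text{where }\Delta=c_1^2-2r\,\mathrm{ch}_2.$$

By formula (2), every torsion-free extension $\bar{\mathcal F}$ is semistable for $H^{g-1}D^g$. So
$$\delta(\bar{\mathcal F})=\Delta(\bar{\mathcal F})H^{g-1}D^{g-1}$$
is a nonnegative integer. Choose an extension that minimizes $\delta$. Taking the double dual does not increase $\delta$, so we may assume that $\bar{\mathcal F}$ is reflexive. Then $\bar{\mathcal F}|_D$ is torsion-free, and so is its restriction $\mathcal F_y$ to a general $\hat A_y$.

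Suppose the general $\mathcal F_y$ is unstable. The relative Harder–Narasimhan filtration gives a quotient $\mathcal Q$ of $\bar{\mathcal F}|_D$, of rank $q$, with $\deg\mathcal Q_y<0$. Let $\iota:D\to\bar X$ be the inclusion, and put $\mathcal F'=\ker(\bar{\mathcal F}\to\iota_*\mathcal Q)$. We have
$$c_1(\iota_*\mathcal Q)=qD,\qquad\mathrm{ch}_2(\iota_*\mathcal Q)=\iota_*c_1(\mathcal Q)-qD^2/2.$$
Since $D^{g+1}=0$ and $\deg\mathcal F=0$, it follows that
$$\delta(\mathcal F')-\delta(\bar{\mathcal F})=2r\deg\mathcal Q_y<0.$$
This contradicts minimality. Thus $\mathcal F_y$ is semistable of degree zero.

For $g=1$ we are done, by Atiyah's classification. Let $g\ge2$. Bogomolov's inequality and the Hodge index theorem give
$$0=\mathrm{ch}_2(\mathcal F_y)H^{g-2}\le\mathrm{ch}_2(\mathcal F_y^{\vee\vee})H^{g-2}\le0.$$
So $\mathcal F_y^{\vee\vee}/\mathcal F_y$ is supported in codimension at least $3$. By [Si, Theorem 2], a reflexive semistable sheaf with these vanishing Chern numbers is an extension of stable bundles with vanishing Chern classes. Such stable bundles are irreducible unitary flat bundles, hence have rank one on $\hat A$. So $\mathcal F_y^{\vee\vee}$ is homogeneous.

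It remains to show that $\mathcal C=(\bar{\mathcal F}|_D)^{\vee\vee}/\bar{\mathcal F}|_D$ vanishes over general $y$. If not, localize $\bar X$ at the generic point of a component of its support that dominates $\mathbb P(V)$. We obtain a regular local ring $(R,\mathfrak m)$ of dimension $n\ge4$, a reflexive module $N$, and an equation $t$ for $D$. The module $N/tN$ embeds in a free $R/t$-module with cokernel $\mathcal C$ of finite length. Local cohomology gives
$$0\to\mathcal C\to H^2_{\mathfrak m}(N)\xrightarrow{\,t\,}H^2_{\mathfrak m}(N)\to0.$$
The module $H^2_{\mathfrak m}(N)$ is dual to $\operatorname{Ext}^{n-2}(N,R)$, which has finite length because $N$ is reflexive. Comparing lengths gives $\mathcal C=0$.

**(4)⇒(2).** Call a coherent $\mathcal D_A$-module *small* if its characteristic variety does not dominate $V$.

The transform of a small module is supported in codimension at least $2$. Indeed, by (S4) the closure of its support misses a general $\hat A_y$. Suppose it contained a divisor $\bar Z\neq D$, and write $\mathcal O(\bar Z)=\pi^*L\otimes\mathcal O(kD)$. Restricting to $\hat A_y$ shows that $L$ is trivial. Then $\bar Z\cap X$ is the zero set of a nonconstant regular function on $X$, which is impossible.

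Let $N=\mathrm{FM}^{-1}(\mathcal F)$. Up to inversion on $A$, it equals $Rp_{A*}(\mathcal P\otimes\mathcal F)[g]$. Here $\mathcal P$ is the pullback of the Poincaré bundle, and $\mathcal D_A$ acts through the universal connection. That connection has a simple pole along $D$, whose polar part is the tautological one-form.

Filter $\mathcal H^jN$ by the images of $R^{g+j}p_{A*}(\mathcal P\otimes\bar{\mathcal F}(kD))$ for $k\ge0$. In positive degrees, the associated graded is a subquotient of the finitely generated $\operatorname{Sym}T_A$-module
$$\bigoplus_{k>0}R^{g+j}p_{A*}\bigl(\mathcal P\otimes\bar{\mathcal F}(kD)|_D\bigr).$$
The corresponding sheaf on $A\times\mathbb P(V)$ is the $(g+j)$-th cohomology of the relative Mukai transform of $\bar{\mathcal F}|_D$. Over general $y$ it vanishes for $j\ne0$ and has finite support for $j=0$. Hence $\mathcal H^jN$ is small for $j\ne0$, and every component of $\operatorname{Ch}(\mathcal H^0N)$ that dominates $V$ has dimension $g$.

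By the Gabber–Kashiwara theorem [HTT, §2.3], there is a holonomic submodule $M\subset\mathcal H^0N$ such that every component of $\operatorname{Ch}(\mathcal H^0N/M)$ has dimension greater than $g$. This quotient is therefore small. So $\mathcal F$ and $\mathrm{FM}(M)$ agree outside codimension $2$. Thus $\mathcal F\cong(\mathcal H^0\mathrm{FM}(M))^{\vee\vee}$, which lies in $\mathsf H(X)$ by (S1).

**(2)⇒(1).** Write $\mathcal F=\mathrm{FM}(N)$. By (S2), $N\in D^{\le0}_h$, and the map $\mathcal F\to\mathcal H^0\mathrm{FM}(\mathcal H^0N)$ is an isomorphism outside codimension $2$. Its source is reflexive and its target is torsion-free, so it is an isomorphism.

**The bijection.** Let $M$ be simple with $\chi(M)>0$, and put $\mathcal F=\mathcal H^0\mathrm{FM}(M)$. Let $\mathcal G\subset\mathcal F$ be a nonzero saturated subsheaf of degree zero. Both $\mathcal G$ and $\mathcal F/\mathcal G$ are semistable of degree zero. If $g\geq2$, both satisfy $\mathrm{ch}_2H^{g-2}\le0$, by Bogomolov's inequality with $D_1=H$ and the Hodge index theorem. These two numbers sum to zero, so $\mathcal G$ satisfies condition (3).

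Thus $\mathcal G=\mathrm{FM}(N)$ with $N\in D_h^{\le0}$. The nonzero map $\mathcal G\to\mathrm{FM}(M)$ gives a surjection $\mathcal H^0N\to M$. Hence
$$\operatorname{rk}\mathcal G=\chi(\mathcal H^0N)\ge\chi(M)=\operatorname{rk}\mathcal F,$$
and $\mathcal F$ is stable.

Conversely, suppose $\mathcal F=\mathcal H^0\mathrm{FM}(M)$ is reflexive and stable. Outside codimension $2$ it is filtered by the transforms of the composition factors of $M$, all of degree zero. So exactly one factor $M_1$ has $\chi>0$, and $\mathcal F\cong\mathcal H^0\mathrm{FM}(M_1)$ by reflexivity. Injectivity is part of (S3). ∎

## 4. Proof of Theorem C

We work in the complex structure $I_1$. Put
$$\omega_\xi=i\sum d\xi_j\wedge d\bar\xi_j,\qquad\omega_\eta=i\sum d\eta_j\wedge d\bar\eta_j,\qquad\omega=\omega_\xi+\omega_\eta.$$
Choose the basis of $V$ so that $\omega_\xi$ represents $H$.

Let $X'\to\bar X$ be a birational morphism from a projective manifold with Kähler form $\omega'$. Let $\varphi=-\log|\tau|^2\ge1$, where $\tau$ is a nonzero holomorphic section of a hermitian line bundle on $X'$.

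**Lemma 1.** *As $R\to\infty$:*

* (a) $\int_{B_R}\omega'^2\wedge\omega_\xi^{g-1}\wedge\omega^{g-1}=O(R^{2g-2})$;
* (b) $\int_{B_R}\varphi\,(\omega+\omega')\wedge\omega^{2g-1}=O(R^{2g}\log R)$;
* (c) $\int_{B_R}\varphi^2\,\omega^{2g}=O(R^{2g+2})$.

*Proof.* Put $\rho_R=R^2+|\eta+\bar\xi|^2=R^2+4|\theta|^2$. This is the restriction to $\lambda=1$ of the hermitian form $R^2|\lambda|^2+|\eta+\lambda\bar\xi|^2$ on $\mathbb E$. Therefore
$$\gamma_R=3\omega_\xi+i\partial\bar\partial\log\rho_R$$
is a smooth closed form on $\bar X$. For $R\geq 1$ we have $\gamma_R=\gamma_1+i\partial\bar\partial v_R$, where $v_R$ is smooth and $0\le v_R\le2\log R$.

The Levi form of $\log\rho_R$ on a vector with $(\xi,\eta)$-components $(a,b)$ is at least
$$\frac{R^2|b|^2}{\rho_R^2}-\frac{2|a||b|}{\rho_R}\ \ge\ \frac{R^2|b|^2}{2\rho_R^2}-\frac{2|a|^2}{R^2}.$$
Hence $\gamma_R\ge0$ everywhere, and $\omega\le CR^2\gamma_R$ on $B_R$. The class of $\gamma_R$ does not depend on $R$, so (a) follows.

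Since $\omega_\eta^{g+1}=0$ and $\omega_\xi\le C\omega'$, the integrand in (b) is at most $C\varphi\,\omega'^g\wedge\omega^g$. It therefore suffices to show that $\int_{X'}\varphi\,\omega'^g\wedge\gamma_R^g=O(\log R)$. Replace the factors $\gamma_R$ by $\gamma_1$ one at a time. If $T$ is the product of the other factors, the difference at each step is
$$\int\varphi\,T\wedge i\partial\bar\partial v_R=\int v_R\,T\wedge i\partial\bar\partial\varphi\le C\log R\int T\wedge\omega',$$
because $i\partial\bar\partial\varphi\le C\omega'$ as currents. The last integral does not depend on $R$.

Finally, the holomorphic volume form of $X$ has a pole of order $g+1$ along $D$. So $\omega^{2g}\le CR^{2g+2}\omega'^{2g}$ on $B_R$. Since $\varphi^2$ is integrable on $X'$, this gives (c). ∎

Now let $(\mathcal F,h)$ be a moderate hyperholomorphic sheaf. Choose $X'$, isomorphic to $\bar X$ over $X\setminus\Sigma$, on which $\mathcal F|_{X\setminus\Sigma}$ extends to a vector bundle. Give this bundle a smooth metric $h_0$, and write $h=h_0e^s$. Moderate growth says that $|s|\le C\varphi$ for a suitable $\varphi$.

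**Quaternionic lines.** For a unit vector $c\in\mathbb C^g$, let
$$\ell_c=\{\xi\in\mathbb C\bar c,\ \eta\in\mathbb Cc\}.$$
This plane is complex for every $I_\lambda$, and $F_h$ is anti-self-dual along its translates. An $SU(2)$-invariant two-form has the shape
$$\sum P_{jk}(d\eta_j\wedge d\bar\eta_k-d\xi_k\wedge d\bar\xi_j)+Q_{jk}\,d\eta_j\wedge d\bar\xi_k+Q'_{jk}\,d\xi_j\wedge d\bar\eta_k,$$
with $Q$ and $Q'$ symmetric. By polarization, it is determined by its restrictions to finitely many fixed $\ell_c$. So it suffices to bound the energy of $F_h|_\ell$ for each $\ell=\ell_c$.

Write $\Lambda_\ell$ for the trace of a $(1,1)$-form along $\ell$. Choose cutoffs $\chi_R(\theta)\geq0$, equal to $1$ on $B_R$ and supported in $B_{2R}$, with $|\partial\bar\partial\chi_R|\le CR^{-2}$.

Since $\operatorname{codim}\Sigma\ge3$, almost every translate of $\ell$ misses $\Sigma$. By a partition of unity and Fubini's theorem, we can therefore integrate by parts along $\ell$ with no contribution from $\Sigma$. In each use below, all terms are locally integrable on $X$, except possibly for one nonnegative term, whose integrability then follows.

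**The energy bound.** We use the Bott–Chern form underlying Donaldson's functional. Let $F_t$ be the curvature of $h_t=h_0e^{ts}$, and let $\nabla'_t$ be the $(1,0)$-part of its Chern connection. Put $b_t=i\operatorname{tr}(sF_t)$. From $\frac d{dt}F_t=\bar\partial\nabla'_ts$ we obtain
$$b_t=b_0-\tfrac t2\,i\partial\bar\partial|s|^2+\Pi_t,\qquad\Pi_t=\int_0^ti\operatorname{tr}(\nabla'_us\wedge\bar\partial s)\,du,\tag{3}$$
$$\operatorname{tr}F_1^2=\operatorname{tr}F_0^2+2i\partial\bar\partial\Bigl(b_0+\int_0^1\Pi_t\,dt\Bigr).\tag{4}$$
Since $s$ is self-adjoint for every $h_t$, we have $0\le\Pi_t\le\Pi_1$. Also $\pm b_0\le C\varphi\,\omega'$.

Anti-self-duality gives $\Lambda_\ell b_1=0$. Apply $\Lambda_\ell$ to (3) at $t=1$ and integrate against $\chi_R$. By Lemma 1(b) and (c),
$$\int_{B_R}\Lambda_\ell\Pi_1\le CR^{-2}\int_{B_{2R}}|s|^2+C\int_{B_{2R}}|b_0|=O(R^{2g}\log R).$$
Along $\ell$, the form $\operatorname{tr}F_1^2$ equals $|F_h|_\ell|^2$ times the volume form. Restrict (4) to $\ell$ and integrate against $\chi_R$. This gives
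$$\int_{B_R}|F_h|_\ell|^2\le C\int_{B_{2R}}\omega'^2\wedge\omega_\xi^{g-1}\wedge\omega^{g-1}+CR^{-2}\int_{B_{2R}}\bigl(|b_0|+\Lambda_\ell\Pi_1\bigr).$$
For the first term we used that the volume form transverse to $\ell$ is dominated by $\omega_\xi^{g-1}\wedge\omega_\eta^{g-1}$. The right side is $O(R^{2g-2}\log R)$, as required.

**Vanishing of $\mathrm{ch}_2$.** The group $H_4(X,\mathbb Q)$ is spanned by real four-dimensional subtori $T\subset\hat A\times\{0\}$. Almost every translate of $T$ misses $\Sigma$. Averaging the Chern–Weil formula over the translates in $B_R$ gives
$$|\langle\mathrm{ch}_2(\mathcal F),T\rangle|\le CR^{-2g}\int_{B_R}|F_h|^2\longrightarrow0.$$

**Semistability.** Let $\mathcal G\subset\mathcal F$ have rank $k>0$. Write $\det\mathcal G=\pi^*L$, and give $L$ a metric with translation-invariant curvature $F_L$. We obtain a nonzero section $\sigma$ of $\bigwedge^k\mathcal F\otimes\pi^*L^{-1}$ on $X\setminus\Sigma$.

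Put $u=\log|\sigma|^2$. After enlarging $\varphi$, we have $|u|\le C\varphi$. On almost every translate of $\ell$, the Poincaré–Lelong inequality gives
$$\Lambda_\ell\,i\partial\bar\partial u\ge\Lambda_\ell\,\pi^*(iF_L).$$
Sum over the $g$ coordinate lines $\ell$. The right side becomes a positive multiple of $\deg L$. Integrating against $\chi_R$ gives
$$R^{2g}\deg L\le CR^{-2}\int_{B_{2R}}\varphi=O(R^{2g-2}\log R).$$
So $\deg\mathcal G\le0$. The same argument applies to $\mathcal F^\vee$, so $\deg\mathcal F=0$. Thus condition (3) of Theorem A holds. ∎

## 5. Results used from the theory of twistor D-modules

By a *twistor module* on a projective manifold $W$ we mean a polarized $\sqrt{-1}\,\mathbb R$-wild pure twistor $\mathcal D$-module of weight zero [Sa2, M1]. We write it as $\mathcal T=(\mathcal M,\mathcal M,\mathsf C)$, with the identity as polarization.

Here $\mathcal M$ is a good coherent module, without $\mathcal O_{\mathbb C}$-torsion, over the ring generated by $\mathcal O_{W\times\mathbb C}$ and $\lambda T_W$. For $|\lambda|=1$, the sesquilinear pairing $\mathsf C$ pairs sections at $\lambda$ with sections at $-\lambda$. Its values are distributions on $W$ that depend continuously on $\lambda$. Put $\Xi(\mathcal T)=\mathcal M|_{\lambda=1}$.

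* **(T1)** The module $\Xi(\mathcal T)$ is semisimple holonomic, and every semisimple holonomic module arises in this way. A twistor module is the orthogonal sum of its parts with strict support. These parts correspond to $\sqrt{-1}\,\mathbb R$-wild harmonic bundles on dense open subsets of their supports [M1, Theorems 19.1.3, 19.4.1]. Tensoring with a harmonic line bundle on $W$ preserves twistor modules.
* **(T2)** For a projective morphism $f$, the $\mathcal H^jf_\dagger\mathcal T$ are pure, have no $\mathcal O_{\mathbb C}$-torsion, and commute with $\Xi$. The hard Lefschetz and decomposition theorems hold. If only $\mathcal H^0$ is nonzero, it is polarized by the induced pairing [M1, Theorem 18.1.1]. Direct images, with their pairings, are compatible with composition and with noncharacteristic restriction to fibres [Sa2, Chapters 1, 3].
* **(T3)** A twistor module on a point has a frame $e_i$, holomorphic near $|\lambda|\le1$, with $\mathsf C(e_i,e_j)=\delta_{ij}$. This frame is unique up to a constant unitary matrix. It therefore defines a hermitian metric on the fibre at $\lambda=1$.

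**Rescaling.** In the irregular case, the harmonic metric need not have moderate growth on $\Xi(\mathcal T)$. The meromorphic extension defined by polynomial growth has the same Stokes filtrations, but its irregular values are multiplied by $2$. These two extensions are $\mathcal Q\mathcal E^1$ and $\mathcal P\mathcal E^1$ in [M1, §1.2].

This rescaling extends to a functor. D'Agnolo and Kashiwara [DK] embed $D^b_h$ fully faithfully into enhanced ind-sheaves, compatibly with the standard operations. Dilation of the extra real variable by $2$ commutes with those operations and with the functor that recovers $\mathrm{DR}$. It preserves the essential image on curves, hence in general by the curve test [M3].

We obtain an autoequivalence $N\mapsto N^{(2)}$ of $D^b_h$. It commutes with projective direct images, inverse images and flat twists, and it satisfies $\mathrm{DR}(N^{(2)})=\mathrm{DR}(N)$. In particular it is $t$-exact.

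Put $\mathsf M(\mathcal T)=\Xi(\mathcal T)^{(2)}$. Then (T1) and (T2) also hold with $\mathsf M$ in place of $\Xi$. We use two further facts.

* **(T4)** If $\mathcal T$ comes from a harmonic bundle $\mathcal V$, then $\mathsf M(\mathcal T)$ is the minimal extension of the flat bundle $\mathcal V$, with the algebraic structure whose regular sections have norms of polynomial growth [M1, §1.2, Chapter 19].
* **(T5)** Suppose $\mathcal T$ comes from $\mathcal V$ on $\mathbb P^1\setminus S$. The complex of meromorphic $L^2$ forms, for the Poincaré metric, maps quasi-isomorphically both to the de Rham complex of $\mathsf M(\mathcal T)$ and to the full $L^2$ complex. The metric on the middle cohomology given by the direct image is, up to a universal constant, the $L^2$ metric on harmonic one-forms. This is the curve case of the direct image theorem ([Sa1]; [M1, Chapter 5, §§8.4, 18.2]).

In (T5), the middle cohomology embeds in $H^1_{dR}(\mathbb P^1\setminus S,\mathcal V)$. Its classes have formal Laurent primitives at all points of $S$, because a minimal extension has no quotient supported at a point.

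Suppose such a class $c$ is represented by a rational form $\beta_0$. Let $u$ be a smooth section of $\mathcal V$ that is meromorphic near $S$, and suppose that $\beta_0-\nabla u$ is bounded in the round metric. Harmonic forms minimize the norm in their $L^2$ class, so
$$\|c\|\le C\,\|\beta_0-\nabla u\|_{L^2},\tag{5}$$
with $C$ universal. The norm on the right is conformally invariant.

## 6. Proof of Theorem B: construction of the metric

Simple summands with $\chi=0$ have $\mathcal H^0\mathrm{FM}=0$. So we may assume that $M$ is simple and $\chi(M)>0$. Choose $\mathcal T$ with $\mathsf M(\mathcal T)=M$. Put $\mathcal F=\mathcal H^0\mathrm{FM}(M)$ and $U=X\setminus\Sigma(M)$.

For $x\in U$, the direct image of $\mathcal T\otimes L_x$ to a point is concentrated in degree zero. Indeed, its other cohomology sheaves are locally free over $\mathbb C$ and vanish at $\lambda=1$. By (T2), (T3) and (S5), we obtain a hermitian metric $h_x$ on each fibre $\mathcal F_x$. We show that $h$ is smooth and hyperholomorphic by Ward's twistor method.

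**The twistor bundle.** The universal $\lambda$-connection depends holomorphically on $(\xi,\eta,\lambda)$. Twist $\mathcal M$ by it and take the direct image of the relative de Rham complex along $A$. Since $\mathcal M$ is good, the result has coherent analytic cohomology and commutes with derived base change.

Use (1) to identify $\mathbb E$ with $X\times\mathbb C$. Over $U\times\mathbb C$, all derived fibres lie in degree zero. We thus obtain a holomorphic vector bundle $\mathcal E$ there. By (S5), its restriction to $\lambda=1$ is $\mathcal F|_U^{an}$.

Fix $x_0\in U$. The disc $\{x_0\}\times\{|\lambda|\le1\}$ has a basis of neighbourhoods isomorphic to polydiscs. So $\mathcal E$ has a holomorphic frame $u$ near it. For $|\lambda|=1$, let $G(x,\lambda)$ be the matrix of the direct image pairing between $u(x,\lambda)$ and $u(x,-\lambda)$.

**Lemma 2.** *$G$ is continuous. For fixed $\lambda$, it is holomorphic in $(\xi,\eta)$.*

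*Proof.* Locally in the parameters, represent the sections $u_i$ by Čech cocycles, and then apply a partition of unity on $A$. This represents $u_i$ by a finite sum $\sum\psi_a\otimes m_a$. The $m_a$ are local sections of $\mathcal M$. The $\psi_a$ are compactly supported smooth forms that depend holomorphically on $(\xi,\eta,\lambda)$.

By the definition of the direct image pairing, an entry of $G$ is a finite sum of terms
$$\bigl\langle\mathsf C(m_a,m_b),\ \psi_a(\xi,\eta,\lambda)\wedge\overline{\psi_b(\xi',\eta',-\lambda)}\bigr\rangle,$$
up to constants and powers of $\lambda$. Here $(\xi',\eta')$ are the coordinates of $x$ at $-\lambda$. For $|\lambda|=1$, formula (1) gives $\overline{\xi'}=-\eta/\lambda$ and $\overline{\eta'}=\xi/\lambda$. Both assertions follow. ∎

Write $u=e\,\Phi$, with $e$ as in (T3). For each $x$, the matrix $\Phi(x,\lambda)$ is holomorphic and invertible near $|\lambda|\le1$, and
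$$G=\tilde\Phi\,\Phi,\qquad\tilde\Phi(x,\lambda)=\Phi(x,-1/\bar\lambda)^*.\tag{6}$$

**Joint analyticity.** We use the classical Hartogs–Siciak argument. The functions $\xi$ and $\eta$ are real-linear in $x\in\mathbb R^{4g}$. By Lemma 2, the Fourier coefficients $G_n(x)$ therefore extend to uniformly bounded holomorphic functions on a ball $\Omega\subset\mathbb C^{4g}$ centred at $x_0$.

By (6), they decay exponentially in $|n|$ at each real $x$. By Baire's theorem, the decay is uniform on some real ball. A real ball is not pluripolar, so the two-constants theorem gives uniform exponential decay on compact subsets of $\Omega$. Thus $G$ is holomorphic near $\{x_0\}\times\{|\lambda|=1\}$ in $\Omega\times\mathbb C$.

By (6), $G$ has a Birkhoff factorization $G_-G_+$ with $G_-(\infty)=1$. Such a factorization is unique, and it depends analytically on parameters by the implicit function theorem. Normalize $e$ so that $\Phi_0=\Phi(x,0)$ is positive hermitian. Then $\Phi=G_+(x,0)^{-1/2}G_+$ is real-analytic in $x$. Hence so is the matrix $\Phi(x,1)^*\Phi(x,1)$ of $h$.

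**The connection.** The $(0,1)$-vectors of $I_\lambda$ are spanned by
$$\partial_{\bar\theta_j}-\lambda\partial_{\alpha_j},\qquad\partial_{\bar\alpha_j}+\lambda\partial_{\theta_j}.$$
If $w$ is one of these vector fields, then $wG=0$ by Lemma 2. So
$$-(w\Phi)\Phi^{-1}=\tilde\Phi^{-1}\,w\tilde\Phi.$$
The left side is holomorphic for $|\lambda|\le1$. The right side is holomorphic for $|\lambda|\ge1$, with at most a simple pole at infinity. Both are therefore affine in $\lambda$. They equal $a(w)$ for a matrix-valued one-form $a$ that does not depend on $\lambda$.

For $z=\alpha_j$ or $z=\theta_j$, evaluation at $\lambda=0$ and $\lambda=\infty$ gives
$$a(\partial_{\bar z})=-(\partial_{\bar z}\Phi_0)\Phi_0^{-1},\qquad a(\partial_z)=(\Phi_0^*)^{-1}\partial_z\Phi_0^*.$$
Thus $d+a$ is a unitary connection. Since $w\Phi+a(w)\Phi=0$, it has $I_\lambda$-holomorphic frames for all $|\lambda|\le1$. Its curvature therefore has type $(1,1)$ for these complex structures and their negatives, which make up the whole hyperkähler family. At $\lambda=1$ it is the Chern connection of $h$. So $F_h$ is $SU(2)$-invariant.

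## 7. Proof of Theorem B: moderate growth

As in Saito's and Sabbah's proofs of the direct image theorem, we integrate over one curve at a time. At each step we keep track of polynomial bounds in all the remaining parameters.

### Setup

Let $\mathcal T$ come from a harmonic bundle $\mathcal V$ on a smooth locally closed subvariety $Y\subset A$ of dimension $d$. After shrinking $Y$, choose an étale map $(t_1,\dots,t_d):Y\to\mathbb A^d$. Choose a normal crossing compactification on which $\mathcal V$ is good and the $t_i$ extend to morphisms to $\mathbb P^1$. All the algebraic data are defined over a countable algebraically closed field $k\subset\mathbb C$.

Put $k_m=k(\mathbb A^m\times X)$, so that $k_{m+1}=k_m(t)$. A complex point $b=(s,x)$ of $\mathbb A^m\times X$ is *generic* if it lies on no proper subvariety defined over $k$. Such a point defines an embedding $k_m\to\mathbb C$.

A function of generic points is *polynomially bounded* if it is at most $C\sum|f_i(b)|$ for finitely many $f_i\in k_m$. The roots of a monic polynomial are bounded in terms of its coefficients. So all conjugates of an element of $\bar k_m$ are polynomially bounded.

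For generic $b=(s,x)$, let $Y_s$ be the fibre of $(t_1,\dots,t_m)$ over $s$. Its closure meets the boundary transversally, so $\mathcal V|_{Y_s}$ is again $\sqrt{-1}\,\mathbb R$-wild. Let $\mathcal T_s$ be its twistor module on $A$, and put $M_s=\mathsf M(\mathcal T_s)$.

The module $M_s$ is defined over $k'=\overline{k(s)}$, and $x$ is generic over $k'$. Hence $x\notin\Sigma(M_s)$, and
$$E_m(b)=H^0(A,\mathrm{DR}(M_s\otimes L_x))$$
has a canonical hermitian metric. By (T4) and flat base change, $E_m(b)=E_m\otimes_{k_m}\mathbb C$ for a fixed finite-dimensional $k_m$-vector space $E_m$.

### The upper bound

**Proposition 3.** *For every $c\in E_m$, the function $\|c(b)\|$ is polynomially bounded.*

*Proof.* We use descending induction on $m$. For $m=d$,
$$E_d(b)=\bigoplus_{y\in Y_s}\mathcal V_y\otimes(L_x)_y.$$
The metric on the universal line bundle is pulled back from a smooth metric on the Poincaré bundle over the compact space $A\times\hat A$. So the assertion follows from (T4), since $k(Y\times X)$ is finite over $k_d$.

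Now let $m<d$, and fix a generic $b=(s,x)$. Embed $Y_s$ in $A\times\mathbb P^1$ as the graph of $t=t_{m+1}$. Let $\mathcal T'$ be the resulting twistor module, and put $N=\mathsf M(\mathcal T')$. Let $q$ and $r$ be the projections to $A$ and $\mathbb P^1$.

*Step 1: $q_\dagger\mathcal T'$ lies in degree zero and has $\mathcal T_s$ as an orthogonal summand.*

The fibres of $q$ are lines, so only the degrees $-1,0,1$ can occur. If $\mathcal H^{-1}q_+N\ne0$, adjunction gives a nonzero submodule of $N$ that is pulled back from $A$. This is impossible, because each simple summand of $N$ has support birational to its image in $A$. By hard Lefschetz, $\mathcal H^1q_+N=0$ as well. The decomposition by strict support gives the summand $\mathcal T_s$.

*Step 2: $Q=r_+(N\otimes L_x)$ lies in degree zero and has no summand supported at a point.*

The module $N$ is flat over $\mathbb P^1$, because its simple summands dominate $\mathbb P^1$. For $p\in\mathbb P^1(k')$, the derived $\mathcal O$-module fibre of $Q$ at $p$ is therefore
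$$R\Gamma\bigl(A,\mathrm{DR}(N|_{A\times p}\otimes L_x)\bigr).$$
The holonomic module $N|_{A\times p}$ is defined over $k'$. By (S2), this fibre lies in degree zero.

The singular points of $Q$ lie in a finite set determined by $\operatorname{Ch}(N)$, so they belong to $\mathbb P^1(k')$. By (T2), $Q$ is a sum of shifted semisimple modules. Taking a nonsingular $p$ shows that $\mathcal H^jQ$ has finite support for $j\ne0$.

A summand $\delta_p[-j]$ contributes to the fibre at $p$ in degree $j-1$. So such summands can occur only for $j=1$. In particular $\mathcal H^{-1}Q=0$. Hard Lefschetz gives $\mathcal H^1Q=0$, which completes this step.

*Step 3: the estimate.*

By Step 2, $Q$ is the minimal extension of a harmonic bundle. By (T2), its fibre at almost every $t$ is $E_{m+1}(b,t)$, with the canonical metric. By Step 1 and composition of direct images, there is an isometric embedding
$$E_m(b)\hookrightarrow H^0(\mathbb P^1,\mathrm{DR}\,Q).$$
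This embedding and the connection on $E_{m+1}$ are defined over $k_m$. So $c$ is represented by a form $v\,dt$, where $v\in E_{m+1}$ does not depend on $b$. This form has formal Laurent primitives over $\bar k_m$ at every point.

Choose a basis $e_i$ of $E_{m+1}$. By induction, $\|e_i(b,t)\|\le C\sum_j|f_j(b,t)|$ for almost all $t$, with $f_j\in k_m(t)$. Let $S\subset\mathbb P^1(\bar k_m)$ be a finite set containing $\infty$, outside which $Q$ is smooth, the $e_i$ form a frame, and $v$ and the $f_j$ are regular.

For $p\in S$, let $z_p$ be the local parameter $t-p$, or $1/t$ if $p=\infty$. Truncate a formal primitive at $p$ to a Laurent polynomial $u_p$ in $z_p$. Take the truncation long enough that all coefficients of $f_j\cdot(v\,dt-\nabla u_p)$ are regular at $p$.

Extend the embedding given by $b$ to $\bar k_m$. Choose $\epsilon(b)>0$, with $1/\epsilon$ polynomially bounded, such that the discs $|z_p|\le3\epsilon$ are disjoint. Let $\chi$ be a fixed cutoff, equal to $1$ on $|z|\le1$ and supported in $|z|\le2$. Put
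$$\beta=v\,dt-\nabla\Bigl(\sum_{p\in S}\chi(z_p/\epsilon)\,u_p\Bigr).$$
On $|z_p|\le\epsilon$, the vanishing of $\beta$ cancels the poles of the $f_j$ at $p$. Outside these discs, every $|z_p|$ is at least $\epsilon$. So the supremum of $|\beta|$ in the round metric is bounded by a fixed polynomial in $1/\epsilon$ and the absolute values of finitely many elements of $\bar k_m$. Now (5) shows that $\|c(b)\|$ is polynomially bounded. ∎

Take $m=0$. Generic points are dense and $h$ is continuous. Hence the entries of $h$ have polynomial growth in an algebraic frame over a dense affine open set.

### The lower bound

By Theorem A, $\det\mathcal F=\pi^*L$ with $L\in\operatorname{Pic}^0(\hat A)$. Let $h_L$ be a flat metric on $L$, and put $u=\log(\det h/\pi^*h_L)$ on $U$. By §6, $u$ is harmonic along the translates of every $\ell_c$. By the upper bound, $u\le C\varphi$ for a suitable $\varphi$ as in Lemma 1.

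Let $x_0\in\Sigma(M)$. Since $\Sigma(M)$ is a finite union of linear subvarieties, a general line $x_0+\ell_c$ meets it locally only at $x_0$. The mean of $u$ over a small sphere about $x$ in $x+\ell_c$ is then a smooth function of $x$ near $x_0$. It equals $u(x)$ for almost all $x$, because almost every translate of $\ell_c$ misses $\Sigma(M)$. So $u$ extends to a harmonic function on $X$.

Lift $u$ to the universal cover. By Lemma 1(b), the mean of $\max(u,0)$ over a ball of radius $R$ is $O(\log R)$. By the mean value property, the same holds for $|u|$. Liouville's theorem then shows that $u$ is constant.

Cramer's rule now gives polynomial bounds for $h^{-1}$. So $h$ is moderate. Together with §6 and (S3), this proves Theorem B. ∎

## 8. Proof of Theorem D

Let $K\in\mathsf H(X)$, and let $i:Z\to X$ be a linear subvariety. By (S1), $Li^*K=\mathrm{FM}(N)$ for a holonomic complex $N$. By (S2), outside finitely many proper linear subvarieties of $Z$, the sheaf $\mathcal H^j(Li^*K)$ is filtered by the transforms of the composition factors of $\mathcal H^jN$. Theorem B shows that $K$ is hyperkähler constructible.

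For the converse we use induction on $g$, the case $g=0$ being trivial. Let $K$ be hyperkähler constructible. By induction, $Li^*K\in\mathsf H(Z)$ for every proper linear subvariety $Z$. By Theorem C, there are proper linear subvarieties $Z_1,\dots,Z_l$, with complement $U$, such that the cohomology sheaves of $K|_U$ are successive extensions of restrictions of objects of $\mathsf H(X)$.

Put $I=\prod I_{Z_j}$. By (S1), the sheaves in $\mathsf H(X)$ are closed under kernels, cokernels and tensor products. So every product of the ideals $I_{Z_j}$ belongs to $\mathsf H(X)$.

For coherent complexes $K'$ and $K''$, Deligne's formula says that
$$\operatorname{Hom}(K'|_U,K''|_U)=\varinjlim_n\operatorname{Hom}(I^n\otimes^LK',K'').\tag{7}$$
It follows that the restrictions of objects of $\mathsf H(X)$ form a full triangulated subcategory of $D^b_{coh}(U)$. This subcategory contains $K|_U$. Using (7) again, we find a morphism $K'\to K$, with $K'\in\mathsf H(X)$, that is an isomorphism on $U$.

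Let $J$ be its cone. Then $J|_U=0$, and $Li_j^*J\in\mathsf H(Z_j)$ for each $j$. By (7), the map $I^n\otimes^LJ\to J$ is zero for large $n$. So $J$ is a direct summand of $J\otimes^L\mathcal O/I^n$.

The partial products of the ideals filter $\mathcal O/I^n$ with quotients $i_{j*}\mathcal G$, where $\mathcal G\in\mathsf H(Z_j)$. For each such quotient,
$$J\otimes^Li_{j*}\mathcal G=i_{j*}(Li_j^*J\otimes^L\mathcal G)\in\mathsf H(X).$$
Hence $J\in\mathsf H(X)$, and therefore $K\in\mathsf H(X)$.

Finally, a holonomic complex is a module exactly when its $j$-th jump locus has complex codimension at least $2|j|$ for all $j$ [Sc, Theorem 4.1]. This is the perversity condition in the definition of a hyperkähler perverse sheaf. ∎
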